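\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newcommand{\GN}{\check G^{\rm GN}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\supp}{{\rm supp}}
\newcommand{\pH}{{}^p{\rm H}}
\newcommand{\pD}{{}^p{\rm D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[The Gaitsgory--Nadler dual group]
{The Gaitsgory--Nadler dual group of an affine spherical variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group and $X$ an affine spherical $G$-variety. By a Tannakian construction, Gaitsgory and Nadler attached to $X$ a reductive subgroup of the Langlands dual group of $G$. They conjectured that the valuation cone of $X$ is one of its Weyl chambers. In this paper we prove this conjecture by means of the equivariant special test configurations of $X$. We also compute the full root datum, and identify the subgroup with the one defined combinatorially by Sakellaridis--Venkatesh and Knop--Schalke. As an application, the central fibres of the test configurations correspond to its Levi subgroups.
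\end{abstract}
\maketitle

\section{Introduction}
The little Weyl group $W_X$ of a spherical $G$-variety $X$ was discovered by Brion \cite{Brion} and studied further by Knop \cite{Knop}. It is a finite reflection group which has the valuation cone $\mathcal V$ of $X$ as a fundamental chamber. In the relative Langlands program \cite{SV,BZSV}, $W_X$ appears as the Weyl group of a \emph{dual group} of $X$. This group maps to the Langlands dual group $\check G$ and is expected to control harmonic analysis on $X$.

There are two constructions of such a group. The first, due to Gaitsgory and Nadler \cite{GN}, extends the geometric Satake correspondence \cite{MV}. For affine $X$ they consider a space $Z$ of meromorphic quasimaps from a curve to $X$. It has strata $Z^\theta$ indexed by the integral points $\theta$ of $\mathcal V$, with intersection complexes $\IC^\theta$. The Hecke functors applied to $\IC^0$ generate a tensor category $\mathbf Q(Z)$, which is the category of representations of a connected reductive subgroup $\GN_X\subset\check G$. They determined the weight lattice $\mathfrak N_0$ of $\GN_X$, but not its roots. They conjectured that $\IC^\theta$ belongs to $\mathbf Q(Z)$ for every $\theta\in\mathcal V\cap\mathfrak N_0$ \cite[Conjecture 7.3.2]{GN}, so that the Weyl group of $\GN_X$ would be $W_X$.

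The second construction is combinatorial. Sakellaridis and Venkatesh \cite{SV} defined a group $G_X^\vee$ from the spherical roots. They obtained a distinguished morphism $G_X^\vee\to\check G$ with image $\GN_X$, under several unproved hypotheses on $\GN_X$. One of these is that its Weyl group is $W_X$. Knop and Schalke \cite{KS} then constructed distinguished morphisms unconditionally, by a method that does not involve $\GN_X$. The comparison of the two groups was left open. The group $\GN_X$ is known for horospherical varieties \cite{GN-horo}, and for symmetric varieties by the work of Chen and Nadler \cite{CN}, which identifies it with Nadler's dual group of a real form \cite{Nadler}. To our knowledge, the conjecture and the comparison have both remained open in general.

In this paper we settle both for all affine spherical varieties (the terminology is explained in Section 2). First we have

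\begin{thm}\label{main-1}
Let $X$ be an affine spherical $G$-variety. The simple objects of $\mathbf Q(Z)$ are exactly the $\IC^\theta$ with $\theta\in\mathcal V\cap\mathfrak N_0$. Hence $\mathcal V$ is a Weyl chamber of $\GN_X$, and the Weyl group of $\GN_X$ is $W_X$.
\end{thm}

A Weyl chamber determines the simple coroots only up to scalars. The next theorem fixes the scalars and the embedding in $\check G$.

\begin{thm}\label{main-2}
The simple coroots of $\GN_X$ are the spherical roots of $X$, normalized to be primitive in the root lattice of $G$. Moreover, $\GN_X$ is the image of a distinguished morphism $G_X^\vee\to\check G$. Thus it is conjugate, under the maximal torus $\check T$ of $\check G$, to the subgroup constructed by Knop and Schalke.
\end{thm}

Both theorems rest on a result about Hecke functors. Let $L$ be the standard Levi subgroup of the stabilizer of the open Borel orbit in $X$, and $2\rho_L$ the sum of its positive roots. For an irreducible $\check G$-module $V_\lambda$, let $d_\lambda$ be the largest weight of $2\rho_L$ on $V_\lambda$.

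\begin{thm}\label{main-3}
The Hecke functor of $V_\lambda$ on $Z$ has perverse amplitude contained in $[-d_\lambda,d_\lambda]$. When it is applied to a simple object of $\mathbf Q(Z)$, the multiplicities in degree $d_\lambda$ count the irreducible components of maximal possible dimension in certain subvarieties of the affine Grassmannian. These subvarieties depend only on the open $G$-orbit of $X$.
\end{thm}

The precise form of Theorem \ref{main-3} is given in Theorems \ref{amplitude} and \ref{count} below.

Our method comes from the work of Li and Li \cite{LL} on equivariant $\mathbb R$-test configurations. They read an equivariant filtration of a multiplicity-free algebra as a function of the highest weight. The linear functions $\theta\in\mathcal V$ give the special test configurations. The central fibre depends only on the face of $\mathcal V$ containing $\theta$ in its relative interior, and it is horospherical for interior $\theta$ (the last case goes back to Popov \cite{Popov}). We use the affine version of this picture in three ways. First, $Z^\theta$ is a space of sections of the test configuration of $\theta$, and this gives its dimension. Second, contraction to the horospherical central fibre bounds the fibres of all Hecke correspondences. Third, far from the walls of $\mathcal V$ these fibres are the horospherical ones, so the bound is attained. A weight argument then lets us move in any direction there without leaving $\mathbf Q(Z)$. Hence no wall of $\GN_X$ can cross the interior of $\mathcal V$.

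The horospherical degeneration is also the source of the fibre functor in \cite{GN}. The third step is a geometric counterpart of the asymptotics of \cite[Section 5]{SV}, which follow ideas of Bernstein. Dimension estimates by semi-infinite orbits, and the count of components of critical dimension, are modelled on \cite{MV} and on the work of Sakellaridis and Wang \cite{SW}. We take the Tannakian theorem of \cite{GN} as an input (Theorem \ref{GN-thm}). The classification of spherical roots is needed only for Theorem \ref{main-2}.

Section 2 collects the known results that we use. Section 3 studies the test configurations and proves the dimension estimates. Theorem \ref{main-3} is proved in Section 4. In Section 5 we prove Theorems \ref{main-1}--\ref{main-2} and apply them to central fibres. The Appendix contains a lemma on root systems.

\section{Preliminaries}
We work over $\mathbb C$. Fix a maximal torus and a Borel subgroup $T\subset B\subset G$.

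\subsection*{Notations}
\begin{itemize}
\item $\Pi_G$ is the set of simple roots, $2\rho$ the sum of the positive roots, and $U^-$ the unipotent radical of the Borel subgroup opposite to $B$;
\item $\mathfrak X(T)$ and $\mathfrak X_*(T)$ are the characters and cocharacters of $T$, hence the cocharacters and characters of $\check T$;
\item $(\cdot,\cdot)$ is a rational scalar product on $\mathfrak X(T)_{\mathbb R}$, invariant under the Weyl group of $G$;
\item $\check\beta$ is the coroot of a root $\beta$, and $\check{\mathfrak g}_{\check\beta}$ the corresponding root space of $\check G$;
\item $\mathcal O=\mathbb C[[t]]$ and $\mathcal K=\mathbb C((t))$. For a vector with entries in $\mathcal K$, $\ord$ is the least order of an entry.
\end{itemize}

\subsection{Affine spherical varieties}
We refer to \cite{Timashev} for this subsection. Let $X$ be a normal affine $G$-variety with an open $B$-orbit, and let $G/H$ be its open $G$-orbit. Then
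$$R:=\mathbb C[X]=\oplus_{\chi\in\mathfrak M_+}R_\chi,$$
where $R_\chi$ is irreducible of highest weight $\chi$ and $\mathfrak M_+$ is a finitely generated saturated monoid. Let $\mathfrak M$ be the lattice it generates, and $\mathfrak N$ the dual lattice. We choose rational $B$-eigenfunctions $f_\chi$, $\chi\in\mathfrak M$, with $f_\chi f_{\chi'}=f_{\chi+\chi'}$. Let
$$r:\mathfrak X_*(T)\to\mathfrak N$$
be the restriction map, $\mathfrak N_0$ its image, and $\check A\subset\check T$ the subtorus with character lattice $\mathfrak N_0$.

Fix $\chi_0\in\mathfrak M_+$ in the relative interior of the cone spanned by $\mathfrak M_+$. The stabilizer $P=LU_P$ of the line $\mathbb Cf_{\chi_0}$ is also the stabilizer of the open $B$-orbit. For a root $\beta$ of $G$,
\begin{align}\label{L-roots}
\beta~\text{is a root of}~L\iff\la\chi_0,\check\beta\ra=0\iff r(\check\beta)=0.
\end{align}
We write $\Pi_L$ for the simple roots of $L$ and put $\kappa_P=2\rho-2\rho_L$.

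The \emph{tails} of $X$ are the weights $\chi+\chi'-\chi''$ with $R_{\chi''}\subset R_\chi\cdot R_{\chi'}$. They span a simplicial cone. Let $\Pi_X$ be the set of generators of its edges, \emph{normalized to be primitive in the root lattice of $G$}. These are the spherical roots. The valuation cone is
$$\mathcal V=\{\theta\in\mathfrak N_{\mathbb R}\mid\la\sigma,\theta\ra\leq0~\text{for all}~\sigma\in\Pi_X\}.$$
It is a fundamental chamber for the group $W_X$ generated by the orthogonal reflections in the spherical roots. In particular $(\sigma,\sigma')\le0$ for distinct $\sigma,\sigma'\in\Pi_X$.

A loop $x\in(G/H)(\mathcal K)$ has a \emph{valuation} $v(x)\in\mathcal V\cap\mathfrak N$ \cite{LV}. It is given, for $\chi\in\mathfrak M_+$, by
$$\la\chi,v(x)\ra=\min_{f\in R_\chi}\ord f(x)=\ord f_\chi(hx)\quad\text{for general}~h\in G.$$

\subsubsection{Spherical roots}
Each $\sigma\in\Pi_X$ is in the following list, written in Bourbaki's coordinates on its support (see \cite{Luna}, \cite[Section 30]{Timashev}, \cite{KS}).
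$$\begin{array}{c|c|c}
\supp\,\sigma&\sigma&\text{associated roots}\\\hline
A_n,~n\geq1&\varepsilon_1-\varepsilon_{n+1}&\sigma\\
B_n,~n\geq2&\varepsilon_1&\sigma\\
C_n,~n\geq3&\varepsilon_1+\varepsilon_2&\sigma\\
F_4&\varepsilon_1&\sigma\\
G_2&\alpha_1+\alpha_2~\text{or}~2\alpha_1+\alpha_2&\sigma\\\hline
A_1\times A_1&\alpha+\alpha'&\alpha,~\alpha'\\
D_n,~n\geq3&2\varepsilon_1&\varepsilon_1-\varepsilon_n,~\varepsilon_1+\varepsilon_n\\
B_3&\varepsilon_1+\varepsilon_2+\varepsilon_3&\varepsilon_1+\varepsilon_3,~\varepsilon_2
\end{array}$$
In the first five rows $\sigma$ is a root of minimal length in its support. In the last three it is the sum of its two associated roots, which are orthogonal. We need three facts from the same references.
\begin{itemize}
\item[(S1)] $\Pi_L\cap\supp\,\sigma$ consists of the simple roots of the support orthogonal to $\sigma$, except that $\alpha_n$ may be missing in the second row and $\alpha_1$ in the third.
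\item[(S2)] In the row $A_1\times A_1$ we have $r(\check\alpha)=r(\check\alpha')$.
\item[(S3)] Let $\alpha,\alpha'\in\Pi_G\setminus\Pi_L$ be distinct, with none of $\alpha,\alpha',\alpha+\alpha'$ in $\Pi_X$. Then some $B$-stable prime divisor of $G/H$ is stable under the minimal parabolic subgroup $P_{\alpha'}$ but not under $P_\alpha$.
\end{itemize}

\subsubsection{The combinatorial dual group}
The group $G_X^\vee$ is the connected reductive group with cocharacter lattice $\mathfrak M+\mathbb Z\Pi_X$, simple coroots $\Pi_X$ and Weyl group $W_X$.

\begin{defi}
A morphism $G_X^\vee\to\check G$ is distinguished if on maximal tori it is induced by the inclusion $\mathfrak M+\mathbb Z\Pi_X\subset\mathfrak X(T)$, and it maps the root space with coroot $\sigma\in\Pi_X$ into the sum of the $\check{\mathfrak g}_{\check\beta}$ with $\beta$ associated to $\sigma$.
\end{defi}

By \cite[Section 7]{KS}, such morphisms exist and their images are conjugate under $\check T$.

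\subsection{Quasimaps and Hecke functors}
Fix a smooth connected projective curve $C$. A point of the ind-stack $Z$ is a triple $z=(c,\mathcal E,\varphi)$. Here $c\in C$, $\mathcal E$ is a $G$-bundle on $C$, and $\varphi$ is a section of $\mathcal E\times^GX$ over $C\setminus\{c\}$ which is generically in $G/H$. We call $z$ \emph{untwisted} if the induced $\pi_0(H)$-torsor over the generic point of $C$ is trivial.

A formal coordinate and a trivialization of $\mathcal E$ at $c$ turn $\varphi$ into a loop $x\in(G/H)(\mathcal K)$. For $\theta\in\mathcal V\cap\mathfrak N$, the stratum $Z^\theta$ consists of the untwisted $z$ such that $v(x)=\theta$ and $\varphi$ takes values in $G/H$ on all of $C\setminus\{c\}$. These strata need not cover $Z$. We denote by $\IC^\theta$ the intersection complex of the closure of $Z^\theta$.

We write the affine Grassmannian as $\Gr=G(\mathcal O)\backslash G(\mathcal K)$. Let $\Gr^\lambda$ be the $G(\mathcal O)$-orbit of $t^\lambda$ for dominant $\lambda$, and $S^\mu$ the $U^-(\mathcal K)$-orbit of $t^\mu$ for $\mu\in\mathfrak X_*(T)$. The $S^\mu$ partition $\Gr$. By \cite[Theorem 3.2]{MV}, $S^\mu$ meets $\overline{\Gr}{}^\lambda$ exactly when $\mu$ is a weight of $V_\lambda$, and then
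\begin{align}\label{MV-dim}
\dim(S^\mu\cap\overline{\Gr}{}^\lambda)=\dim(S^\mu\cap\Gr^\lambda)=\la\rho,\lambda+\mu\ra.
\end{align}
Put
$$d_\lambda=\max\{\la2\rho_L,\mu\ra\mid\mu~\text{is a weight of}~V_\lambda\}.$$
Then $d_{\lambda'}\leq d_\lambda$ for $\lambda'\le\lambda$. The longest element $w_L$ of the Weyl group of $L$ sends $\rho_L$ to $-\rho_L$. Hence $d_{\lambda^*}=d_\lambda$, where $\lambda^*$ is the highest weight of $V_\lambda^*$.

For $g\in\Gr$, let $gz$ be the modification of $z$ at $c$ whose loop is $gx$. It agrees with $z$ outside $c$. The pairs $(z,gz)$ with $g\in\overline{\Gr}{}^\lambda$ form the Hecke stack $\mathcal H_\lambda$. Its projections $p_1,p_2$ to $Z$ are proper, and locally trivial in the smooth topology, with fibres $\overline{\Gr}{}^\lambda$ and $\overline{\Gr}{}^{\lambda^*}$. Let $\mathcal S_\lambda$ be the Satake sheaf on $\mathcal H_\lambda$, which restricts to the intersection complex on these fibres. The Hecke functor is
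$$\mathsf H_\lambda(\mathcal F)=p_{1!}(\mathcal S_\lambda\otimes p_2^*\mathcal F).$$
Along $p_2$ the integrand is locally an external product. So $\mathsf H_\lambda$ commutes with Verdier duality and preserves purity.

All our complexes are supported where the pole order at $c$ is bounded. After restricting to a finite type open part and adding a level structure away from $c$, these supports become schemes of finite type, and the Hecke correspondences lift to them. Weights are taken in the sense of mixed Hodge modules \cite{Saito} on these schemes.

\subsection{The theorem of Gaitsgory and Nadler}
The category $\mathbf Q(Z)$ is generated under direct sums and summands by the perverse cohomology sheaves $\pH^j\mathsf H_\lambda(\IC^0)$. Its objects also carry an equivariance under modifications away from $c$; we only work with the underlying sheaves. By associativity of convolution, $\mathbf Q(Z)$ is stable under each $\pH^j\mathsf H_\lambda$.

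\begin{thm}[\cite{GN,GN-horo}; see also {\cite[Section 3]{SV}}]\label{GN-thm}
There are a connected reductive subgroup $\GN_X\subset\check G$ and an equivalence $\mathbf Q(Z)\simeq{\rm Rep}(\GN_X)$ with the following properties.
\begin{itemize}
\item[(1)] The object $\oplus_j\pH^j\mathsf H_\lambda(\IC^0)$ corresponds to the restriction of $V_\lambda$.
\item[(2)] $\check A$ is a maximal torus of $\GN_X$. There is a closed Weyl chamber $\mathcal C\subset\mathcal V$ of $\GN_X$ such that the simple objects of $\mathbf Q(Z)$ are the $\IC^\theta$ with $\theta\in\mathcal C\cap\mathfrak N_0$. The object $\IC^\theta$ corresponds to the irreducible module $E_\theta$ of extreme weight $\theta$.
\item[(3)] The grading by $j$ in (1) is, up to sign, the grading of $V_\lambda$ by the cocharacter $2\rho_L$. In particular $\GN_X$ centralizes $2\rho_L$.
\end{itemize}
\end{thm}

The fibre functor is built from nearby cycles along a horospherical degeneration. It commutes with each $\pH^j\mathsf H_\lambda$, and so (3) is the horospherical computation of \cite{GN-horo}. Replacing $V_\lambda$ by its dual in the conventions changes $\GN_X$ by a Chevalley involution, which does not affect our results.

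\section{Special test configurations and dimension estimates}

\subsection{Local structure of the total space}
Let $\theta\in\mathcal V\cap\mathfrak N$. Since $\theta$ is non-positive on the tails, the subspaces $\oplus_{\la\chi,\theta\ra\geq s}R_\chi$ form a multiplicative filtration of $R$, as in \cite[Section 3]{LL}. Its Rees algebra defines the special test configuration
\begin{align}\label{rees}
\mathcal X_\theta={\rm Spec}\left(\oplus_{\chi\in\mathfrak M_+}t^{-\la\chi,\theta\ra}\mathbb C[t]\otimes R_\chi\right)\longrightarrow\mathbb A^1.
\end{align}
It equals $X\times\mathbb C^*$ over $t\ne0$. Its central fibre $X_\theta$ is an affine spherical variety with weight monoid $\mathfrak M_+$.

For $\chi\in\mathfrak M_+$, let ${\rm ev}_\chi:X\to R_\chi^*$ be the evaluation map, so that $\la\chi,v(x)\ra=\ord\,{\rm ev}_\chi(x)$. The orbit statement in (1) below is due to Luna and Vust \cite{LV}.

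\begin{prop}\label{local}
There are an irreducible $G$-module $W$ of lowest weight $-\kappa_P$ and an equivariant morphism $w:G/H\to\mathbb P(W)$ with the following properties. For every $\theta\in\mathcal V\cap\mathfrak N$, the union $\mathcal U_\theta$ of the open orbits of the fibres of $\mathcal X_\theta$ is open, and smooth over $\mathbb A^1$. Moreover:
\begin{itemize}
\item[(1)] A loop has valuation $\theta$ if and only if it extends to a section of $\mathcal U_\theta$ over $\mathcal O$. These loops form a single $G(\mathcal O)$-orbit. It has a representative $x_\theta$, with $x_\theta=t^{-\mu}x_0$ whenever $\theta=r(\mu)$.
\item[(2)] The morphism $w$ extends to $\mathcal U_\theta$, and the pull-back of the hyperplane bundle is $\det T_{\mathcal U_\theta/\mathbb A^1}$.
\item[(3)] Each of the vectors $t^{-\la\chi,\theta\ra}{\rm ev}_\chi(x_\theta)$, and a generator of the line $w(x_\theta)$, has the form
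\begin{align}\label{expansion}
e_-+\sum_\beta t^{-\la\beta,\theta\ra}e_\beta.
\end{align}
Here $e_-$ is a lowest weight vector, and $\beta$ runs over finitely many non-zero elements of $\mathbb R_{\ge0}\Pi_X$. The data $e_-,\beta,e_\beta$ do not depend on $\theta$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\tilde f_\chi=t^{-\la\chi,\theta\ra}f_\chi$ and $\mathcal X^\circ=\{\tilde f_{\chi_0}\neq0\}\subset\mathcal X_\theta$. By the local structure theorem \cite{BLV,Knop}, the action gives an isomorphism $U_P\times\mathcal A\to\mathcal X^\circ$. Here $\mathcal A$ is the $L$-stable subvariety cut out by the functions $\xi\tilde f_{\chi_0}$, with $\xi$ in the nilradical opposite to $\mathfrak u_P$. By \eqref{L-roots}, $R_\chi^{U_P}=\mathbb Cf_\chi$. Therefore
$$\mathbb C[\mathcal A]=\mathbb C[\mathcal X^\circ]^{U_P}=\oplus_{\chi\in\mathfrak M}\mathbb C[t]\tilde f_\chi.$$
So $\mathcal X^\circ$ is smooth over $\mathbb A^1$, and each of its fibres is a single $P$-orbit. Hence $\mathcal U_\theta=G\cdot\mathcal X^\circ$ is open and smooth over $\mathbb A^1$. Over $t\neq0$ we have $\mathcal A=A\times\mathbb C^*$, where the slice $A\cong{\rm Spec}\,\mathbb C[\mathfrak M]$ of $X$ does not depend on $\theta$. Let $x_\theta$ be the section of $\mathcal A$ on which all $\tilde f_\chi$ equal $1$. As a point of $A(\mathcal K)$ it is given by $f_\chi(x_\theta)=t^{\la\chi,\theta\ra}$. Thus $x_{r(\mu)}=t^{-\mu}x_0$.

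If $v(x)=\theta$, then $x$ is a section of $\mathcal X_\theta$, and $\tilde f_{\chi_0}(hx)$ is a unit for general $h\in G$. So $x$ is a section of $\mathcal U_\theta$. The converse holds because all $\tilde f_\chi$ are units on $\mathcal X^\circ$. The map $G\times\mathbb A^1\to\mathcal U_\theta$, $(h,t)\mapsto hx_\theta(t)$, is smooth and surjective. Hensel's lemma now gives (1).

For (2), choose a basis of $\mathfrak u_P$, and elements of $\mathfrak t$ that induce a frame on $A$. Let $s$ be the wedge product of the corresponding vector fields. It is a section of $\det T_{\mathcal U_\theta/\mathbb A^1}$ which vanishes nowhere on $\mathcal X^\circ$. On $\mathcal X^\circ$ the vector fields of $[\mathfrak l,\mathfrak l]+\mathfrak u_P$ are tangent to the $U_P$-orbits. Hence $s$ is a $P$-eigenvector of weight $\kappa_P$. Its $G$-translates span an irreducible module $W^*$ of highest weight $\kappa_P$, and they generate the line bundle on $G\cdot\mathcal X^\circ$. Their restrictions to $G/H$ do not depend on $\theta$. This defines $w$ and proves (2).

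For (3), let $s_0$ be $f_\chi$ or $s$. Let $s'$ be a weight vector in the same module, whose weight is that of $s_0$ minus $\beta\neq0$. Then $s'/s_0$ is regular on $\mathcal X^\circ$ and has $T$-weight $-\beta$. If it is not zero on $A$, then $\beta\in\mathfrak M$ and $s'/s_0=af_{-\beta}$ on $A$, for a constant $a\neq0$. Its value on $x_\theta$ is $at^{-\la\beta,\theta\ra}$. This lies in $\mathcal O$ for every $\theta\in\mathcal V\cap\mathfrak N$, so $\beta\in\mathbb R_{\geq0}\Pi_X$.
\end{proof}

\subsection{Dimension of the strata}
For a loop $x$, choose a generator $e\in W\otimes\mathcal K$ of the line $w(x)$, and set
$$\delta_x(g)=\ord(e)-\ord(ge),\quad g\in\Gr.$$
For any $z=(c,\mathcal E,\varphi)\in Z$, the rational section $w\circ\varphi$ defines a line subbundle $\mathcal L_z\subset\mathcal E\times^GW$. Near $c$ it is generated by $t^{-\ord(e)}e$. Hence
\begin{align}\label{degree}
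\delta_x(g)=\deg\mathcal L_z-\deg\mathcal L_{gz}.
\end{align}

\begin{prop}\label{dim-strata}
Each $Z^\theta$ is a smooth locally closed substack of $Z$. If $z\in Z^{\theta'}$ has loop $x$ and $gz\in Z^\theta$, then
$$\dim_{gz}Z^\theta=\dim_zZ^{\theta'}+\delta_x(g).$$
\end{prop}

\begin{proof}
Replace $t^{-\la\chi,\theta\ra}\mathbb C[t]$ in \eqref{rees} by $\mathcal O_C(\la\chi,\theta\ra c)$. This gives families $\mathcal U_{\theta,c}\subset\mathcal X_{\theta,c}$ over $C$. The condition that $\varphi$ extends to a section of $\mathcal E\times^G\mathcal X_{\theta,c}$ is closed. The further condition that it lies in $\mathcal U_{\theta,c}$ is open, since $C$ is complete. Triviality of a finite cover of $C\setminus\{c\}$ is locally constant in families. So by Proposition \ref{local} (1), $Z^\theta$ is open and closed in the stack of triples $(c,\mathcal E,\varphi)$ with $\varphi$ a section of $\mathcal E\times^G\mathcal U_{\theta,c}$.

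Let $\mathcal T$ be the pull-back by $\varphi$ of the relative tangent bundle. The deformations of $(\mathcal E,\varphi)$ are governed by the complex $[{\rm ad}\,\mathcal E\to\mathcal T]$ in degrees $-1,0$. The map is surjective because the fibres of $\mathcal U_{\theta,c}$ are homogeneous. The obstruction space is thus ${\rm H}^2$ of a vector bundle on $C$, which is zero. Hence $Z^\theta$ is smooth over $C$, of relative dimension $\chi(C,\mathcal T)-\chi(C,{\rm ad}\,\mathcal E)$. We have $\deg{\rm ad}\,\mathcal E=0$, and $\deg\mathcal T=-\deg\mathcal L_z$ by Proposition \ref{local} (2). By Riemann--Roch, $\dim_zZ^\theta+\deg\mathcal L_z$ is independent of $z$ and $\theta$. Now use \eqref{degree}.
\end{proof}

\subsection{Comparison with the horospherical central fibre}
If $e_-$ is a lowest weight vector of weight $-\chi$, then
\begin{align}\label{horo}
\ord(ge_-)=-\la\chi,\mu\ra\quad\text{for}~g\in S^\mu.
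\end{align}
By \eqref{expansion}, these vectors describe the horospherical central fibre. Contracting to them gives an inequality for every loop.

\begin{prop}\label{bound}
For every loop $x\in(G/H)(\mathcal K)$, dominant $\lambda$ and $k\in\mathbb Z$,
\begin{align}\label{bound-eq}
\dim\{g\in\overline{\Gr}{}^\lambda\mid\delta_x(g)\leq k\}\leq\la\rho,\lambda\ra+\frac{d_\lambda+k}2.
\end{align}
\end{prop}

\begin{proof}
Choose the generator $e$ of $w(x)$ with $\ord(e)=0$. Translating $x$ by an element of $G$ does not change the left-hand side. Since $W$ is irreducible, we may thus assume that the $e_-$-coordinate of $e$ is a unit, and then that it is $1$. Let $\nu$ be a regular dominant cocharacter. The vectors
$$e_a=a^{\la\kappa_P,\nu\ra}\nu(a)e,\quad a\in\mathbb C^*,$$
depend polynomially on $a$, with $e_1=e$ and $e_0=e_-$. The set
$$\{(a,g)\in\mathbb A^1\times\overline{\Gr}{}^\lambda\mid\ord(ge_a)\geq-k\}$$
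is closed, so it is proper over $\mathbb A^1$. Its fibres over $a\neq0$ are translates of the set in \eqref{bound-eq}. By semicontinuity, their dimension is at most that of the fibre over $0$. By \eqref{horo}, this fibre is the union of the sets $S^\mu\cap\overline{\Gr}{}^\lambda$ with $\la\kappa_P,\mu\ra\leq k$. By \eqref{MV-dim}, each non-empty one has dimension
$$\la\rho,\lambda\ra+\frac{\la2\rho_L,\mu\ra+\la\kappa_P,\mu\ra}2\leq\la\rho,\lambda\ra+\frac{d_\lambda+k}2.$$
\end{proof}

Far from the walls of $\mathcal V$, no contraction is needed.

\begin{prop}\label{deep}
For each dominant $\lambda$ there is $N>0$ with the following property. If $\theta\in\mathcal V\cap\mathfrak N$ satisfies $\la\sigma,\theta\ra\leq-N$ for all $\sigma\in\Pi_X$, then
$$v(gx_\theta)=\theta-r(\mu)\quad\text{and}\quad\delta_{x_\theta}(g)=\la\kappa_P,\mu\ra\quad\text{for all}~g\in S^\mu\cap\overline{\Gr}{}^\lambda.$$
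\end{prop}

\begin{proof}
Consider $W$ and the modules $R_\chi^*$ for a finite set of generators $\chi$ of $\mathfrak M_+$. There is $M$ such that, for all $g\in\overline{\Gr}{}^\lambda$, both $g$ and $g^{-1}$ act on these modules with poles of order at most $M$. In particular $\ord(ge_-)\leq M$. For $N$ large, all exponents $-\la\beta,\theta\ra$ in \eqref{expansion} exceed $2M$. Then $g$ sends the sum over $\beta$ to a vector of order greater than $M$. So the image of \eqref{expansion} under $g$ has the same order as $ge_-$, and \eqref{horo} gives both formulas.
\end{proof}

\begin{defi}\label{critical}
For a loop $x$ and $\theta\in\mathcal V\cap\mathfrak N$, set
$$F_\lambda(x,\theta)=\{g\in\Gr^\lambda\mid v(gx)=\theta\}.$$
A critical component of $F_\lambda(x,\theta)$ is an irreducible component of some level set $F_\lambda(x,\theta)\cap\{\delta_x=k\}$ whose dimension equals $\la\rho,\lambda\ra+(d_\lambda+k)/2$. We denote their number by $c_\lambda(\theta',\theta)$, where $\theta'=v(x)$.
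\end{defi}

The level sets are locally closed, and only finitely many are non-empty. By Proposition \ref{local} (1), the number depends on $x$ only through $v(x)$. By Proposition \ref{bound}, the critical dimension is the largest possible one. Hence the count is additive when $F_\lambda(x,\theta)$ is partitioned into finitely many locally closed subsets.

\section{Perverse cohomology of the Hecke functors}

\subsection{The amplitude}

\begin{thm}\label{amplitude}
For every perverse sheaf $\mathcal F$ on $Z$, we have $\pH^j\mathsf H_\lambda(\mathcal F)=0$ when $|j|>d_\lambda$.
\end{thm}

\begin{proof}
By Verdier duality it suffices to show that $\mathsf H_\lambda$ maps $\pD^{\le0}$ to $\pD^{\leq d_\lambda}$. The function $z\mapsto\deg\mathcal L_z$ is constructible. Indeed, in a family over an integral base, the line subbundle over the generic point spreads out to an open subset of the base. So, locally on $Z$, we can partition $\mathcal H_\lambda$ into finitely many locally closed pieces, on each of which the relative position $\lambda'\leq\lambda$ and the integer $k=\deg\mathcal L_z-\deg\mathcal L_{gz}$ are constant.

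Exchanging $z$ and $gz$ replaces $(\lambda',k)$ by $(\lambda'^*,-k)$. By \eqref{degree} and Proposition \ref{bound}, the fibres of $p_1$ and $p_2$ on such a piece have dimensions at most
$$a_1=\la\rho,\lambda'\ra+\frac{d_\lambda+k}2\quad\text{and}\quad a_2=\la\rho,\lambda'\ra+\frac{d_\lambda-k}2,$$
respectively. If the fibres of a morphism $p$ have dimension at most $a$, then $p^*$ and $p_!$ map $\pD^{\leq0}$ to $\pD^{\leq a}$ \cite[4.2.4]{BBD}. On the piece, $\mathcal S_\lambda$ has locally constant cohomology sheaves in degrees at most $-\la2\rho,\lambda'\ra$. Hence the contribution of the piece to $\mathsf H_\lambda(\mathcal F)$ lies in perverse degrees at most
$$a_1+a_2-\la2\rho,\lambda'\ra=d_\lambda.$$
The complex $\mathsf H_\lambda(\mathcal F)$ is a successive extension of these contributions.
\end{proof}

\begin{rem}\label{strict}
If $\lambda'\neq\lambda$, then $\mathcal S_\lambda$ lies in degrees strictly less than $-\la2\rho,\lambda'\ra$ on the piece. So these pieces contribute only to $\pD^{\leq d_\lambda-1}$.
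\end{rem}

\subsection{Multiplicities in the top degree}

\begin{thm}\label{count}
Suppose that $\IC^\theta$ is a simple object of $\mathbf Q(Z)$ and that $Z^{\theta'}\neq\emptyset$. Then the multiplicity of $\IC^{\theta'}$ in $\pH^{d_\lambda}\mathsf H_\lambda(\IC^\theta)$ is $c_\lambda(\theta',\theta)$. In particular, $\IC^{\theta'}$ belongs to $\mathbf Q(Z)$ if this number is positive.
\end{thm}

\begin{proof}
Write $d=d_\lambda$, and let $i:Z^{\theta'}\to Z$ be the inclusion.

\emph{Step-1: Restriction to the stratum.} The functor $i^*$ is right t-exact. So for $K\in\pD^{\leq d}$,
\begin{align}\label{restrict}
\pH^d(i^*K)=\pH^0(i^*\,\pH^dK).
\end{align}
For a simple perverse sheaf $\mathcal F$, the sheaf $\pH^0(i^*\mathcal F)$ equals $i^*\mathcal F$ if the generic point of its support lies in $Z^{\theta'}$, and is zero otherwise. Now $\pH^d\mathsf H_\lambda(\IC^\theta)$ is a sum of sheaves $\IC^{\theta''}$ from $\mathbf Q(Z)$. By Theorem \ref{amplitude}, the required multiplicity is therefore the generic rank of $\pH^d(i^*\mathsf H_\lambda(\IC^\theta))$ on any component of $Z^{\theta'}$.

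\emph{Step-2: Removing the boundary.} The sheaf $\IC^\theta$ is the sum of the intersection complexes $\IC_Y$, where $Y$ runs over the connected components of $Z^\theta$. Fix $Y$, and put
$$K=\mathsf H_\lambda(\IC_Y),\qquad n=\dim Y+\la2\rho,\lambda\ra.$$
Then $K$ is pure of weight $n$. Thus $\pH^dK$ is semisimple, and by \eqref{restrict}, $\pH^d(i^*K)$ is pure of weight $n+d$.

Let $\mathcal H^\circ\subset\mathcal H_\lambda$ be the locus where the relative position is $\lambda$ and $p_2$ takes values in $Y$. It is open in the support of $\mathcal S_\lambda\otimes p_2^*\IC_Y$, and this complex restricts to $\mathbb Q[n]$ on it. We get a triangle
$$K^\circ\to K\to K'\to K^\circ[1],\qquad K^\circ=p_{1!}\mathbb Q_{\mathcal H^\circ}[n],$$
where $K'$ is the contribution of the complement. The restriction of $\IC_Y$ to $\overline Y\setminus Y$ lies in $\pD^{\leq-1}$. By the proof of Theorem \ref{amplitude} and Remark \ref{strict}, $K'\in\pD^{\leq d-1}$. Also $i^*K'$ has weights at most $n$, since it is obtained from a pure complex of weight $n$ by $*$-restrictions and a $!$-pushforward. In the exact sequence
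$$\pH^{d-1}(i^*K')\to\pH^d(i^*K^\circ)\to\pH^d(i^*K)\to0,$$
the first term thus has weights at most $n+d-1$. Hence
\begin{align}\label{top-weight}
\pH^d(i^*K)={\rm gr}^W_{n+d}\,\pH^d(i^*K^\circ).
\end{align}

\emph{Step-3: The generic stalk.} Let $z$ be a general point of a component of $Z^{\theta'}$ of dimension $n'$, and let $x$ be its loop. The fibre of $\mathcal H^\circ$ over $z$ is
$$F_Y=\{g\in\Gr^\lambda\mid gz\in Y\}.$$
By Proposition \ref{dim-strata}, $\delta_x$ takes the constant value $k=\dim Y-n'$ on $F_Y$. Near $z$, the sheaf $\pH^d(i^*K^\circ)$ is a local system shifted by $n'$. Its fibre is ${\rm H}_c^{2a}(F_Y)$, where
$$2a=n+d-n'=\la2\rho,\lambda\ra+d+k.$$
By Proposition \ref{bound}, $\dim F_Y\leq a$. So ${\rm H}_c^{2a}(F_Y)$ is pure of weight $2a$, and has a basis indexed by the components of $F_Y$ of dimension $a$. (It is zero if $a\notin\mathbb Z$.) The shifted local system has weight $2a+n'=n+d$. By \eqref{top-weight}, the rank of $\pH^d(i^*K)$ at $z$ is the number of these components.

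A modification at $c$ changes nothing outside $c$, so $gz\in Z^\theta$ if and only if $v(gx)=\theta$. Hence the non-empty $F_Y$ form a finite partition of $F_\lambda(x,\theta)$. Summing over $Y$ gives the Theorem.
\end{proof}

\section{The root datum of $\GN_X$}

\subsection{The Weyl chamber}
We first check that the top degree sees every direction in $\mathfrak N_0$.

\begin{lem}\label{directions}
For every $\eta\in\mathfrak N_0$ there are a dominant $\lambda$ and a weight $\mu$ of $V_\lambda$ with $r(\mu)=\eta$ and $\la2\rho_L,\mu\ra=d_\lambda$.
\end{lem}

\begin{proof}
Let $\nu\in\mathfrak X_*(T)$ correspond under the scalar product to a positive multiple of $\rho_L$. It is a rational combination of coroots of $L$, so $r(\nu)=0$. Choose $\mu_0$ with $r(\mu_0)=\eta$, and put $\mu=\mu_0+l\nu$. For large $l$, some closed Weyl chamber of $G$ contains both $\mu$ and $\nu$. Then $\mu$ maximizes $\la\rho_L,\cdot\ra$ on its Weyl group orbit. Take $\lambda$ to be the dominant element of this orbit.
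\end{proof}

\begin{proof}[Proof of Theorem \ref{main-1}]
By Theorem \ref{GN-thm} (2), we must show that $\mathcal C=\mathcal V$. Both are closed convex cones of full dimension, and $\mathcal C\subset\mathcal V$. Suppose that they differ. Then a facet of $\mathcal C$ meets the interior of $\mathcal V$. Choose $\theta_0\in\mathfrak N_0$ in this intersection. Choose also $\eta\in\mathfrak N_0$ strictly on the other side of that facet from $\mathcal C$. Take $\lambda,\mu$ as in Lemma \ref{directions}, and set
$$\theta=l\theta_0\in\mathcal C,\qquad\theta'=l\theta_0+\eta\notin\mathcal C.$$

For large $l$, the point $\theta'$ lies in $\mathcal V\cap\mathfrak N_0$ and satisfies the hypothesis of Proposition \ref{deep}. By Proposition \ref{local} (1), $x_{\theta'}\in G(\mathcal K)x_0$. So $Z^{\theta'}$ contains a modification of the constant quasimap, and is non-empty. By Proposition \ref{deep},
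$$S^\mu\cap\Gr^\lambda\subset F_\lambda(x_{\theta'},\theta)\cap\{\delta_{x_{\theta'}}=\la\kappa_P,\mu\ra\}.$$
By \eqref{MV-dim}, the left-hand side has the critical dimension
$$\la\rho,\lambda+\mu\ra=\la\rho,\lambda\ra+\frac{d_\lambda+\la\kappa_P,\mu\ra}2.$$
Thus $c_\lambda(\theta',\theta)>0$, and $\IC^{\theta'}$ belongs to $\mathbf Q(Z)$ by Theorem \ref{count}. This contradicts $\theta'\notin\mathcal C$.

Finally, the scalar product extends to an invariant form on $\check{\mathfrak g}$. So the Weyl group of $\GN_X$ is generated by the orthogonal reflections in the walls of $\mathcal V$. Hence it is $W_X$.
\end{proof}

Let $V_\lambda^{\rm top}$ be the $\GN_X$-module corresponding to $\pH^{d_\lambda}\mathsf H_\lambda(\IC^0)$. By Theorem \ref{GN-thm} (3), it is the weight space of $2\rho_L$ in $V_\lambda$ of weight $d_\lambda$ or $-d_\lambda$. These two spaces are exchanged by $w_L$, so they are isomorphic $\check A$-modules. If $F_\lambda(x_\theta,0)$ is non-empty, then $x_\theta\in G(\mathcal K)x_0$ and $Z^\theta\neq\emptyset$. Hence Theorem \ref{count} gives
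\begin{align}\label{branching}
V_\lambda^{\rm top}\cong\oplus_{\theta\in\mathcal V\cap\mathfrak N_0}E_\theta^{\oplus c_\lambda(\theta,0)},\qquad c_\lambda(\theta,0)=0~\text{for}~\theta\notin\mathfrak N_0.
\end{align}

\subsection{The simple coroots}
Call $\sigma\in\Pi_X$ \emph{ambiguous} if it is $\alpha_1+\dots+\alpha_n$ with support of type $A_n$, $n\geq2$, and $r(\check\alpha_1)=r(\check\alpha_n)$. An example is the spherical root of ${\rm SL}_3/{\rm GL}_2$. There, Theorems \ref{main-1} and \ref{GN-thm} alone do not distinguish a root ${\rm SL}_2$ in ${\rm PGL}_3$ from ${\rm SO}_3$. We treat such roots by passing to a torus bundle.

\begin{proof}[Proof of Theorem \ref{main-2}]
A coroot of $\GN_X$ extends to a morphism ${\rm SL}_2\to\check G$. So it lies in the coroot lattice of $\check G$, which is the root lattice of $G$. By Theorem \ref{main-1}, a system of simple coroots of $\GN_X$ is therefore
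$$\{m_\sigma\sigma\mid\sigma\in\Pi_X\},\quad m_\sigma\in\mathbb N_+.$$

\emph{Step-1: The root spaces.} The root with coroot $m_\sigma\sigma$ is the linear form $\chi\mapsto2(\chi,\sigma)/(m_\sigma(\sigma,\sigma))$ on $\mathfrak M$. Decompose its root vector in the root spaces of $\check{\mathfrak g}$. If it has a non-zero component in $\check{\mathfrak g}_{\check\beta}$, then $r(\check\beta)$ equals this linear form. Also $\la\rho_L,\check\beta\ra=0$, by Theorem \ref{GN-thm} (3). Lemma \ref{root-lem} in the Appendix now shows that $m_\sigma=1$ unless $\sigma$ is ambiguous. It also shows that $\beta$ is associated to $\sigma$ whenever $m_\sigma=1$.

\emph{Step-2: Removing the ambiguous roots.} Let $\sigma=\alpha_1+\dots+\alpha_n$ be ambiguous. We claim that $G/H$ has a $B$-stable prime divisor $D$ which is stable under $P_{\alpha_n}$ but not under $P_{\alpha_1}$. Both $\alpha_1$ and $\alpha_n$ have positive scalar product with $\sigma$, so they lie in neither $\Pi_L$ nor $\Pi_X$. For $n\ge3$ the same reason gives $\alpha_1+\alpha_n\notin\Pi_X$, and (S3) applies. For $n=2$ we use the sharper form of (S3) in \cite{Luna}, \cite[Section 30]{Timashev}: each simple root outside $\Pi_L\cup\Pi_X$ moves exactly one such divisor, and two of these roots can move the same divisor only if they are orthogonal. Since $\alpha_1,\alpha_2$ are not orthogonal, the claim follows.

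A positive multiple of $D$ defines a $G$-linearized line bundle. Its canonical section $s_D$ is a $B$-eigenvector, whose weight $\omega$ satisfies
$$\la\omega,\check\alpha_1\ra>0=\la\omega,\check\alpha_n\ra.$$
Since $\sigma$ is ambiguous, $\omega\notin\mathfrak M_{\mathbb Q}$. Let $\pi:O'\to G/H$ be the complement of the zero section in the dual bundle. Then $s_D$ is a function on $O'$, linear along the fibres. The identity component of the stabilizer of $x_0$ in $T$ acts non-trivially on the fibre over $x_0$, because $\omega\notin\mathfrak M_{\mathbb Q}$. So the preimage of the open $B$-orbit is a single $B$-orbit. Thus $O'$ is a spherical homogeneous space with the same $P$, and with lattice $\mathfrak M'=\mathfrak M\oplus\mathbb Z\omega$. It is quasi-affine, so it is the open orbit of the affine spherical variety $X'={\rm Spec}\,\mathbb C[O']$. We mark the data of $X'$ with a prime.

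Every loop $x$ in $G/H$ lifts to a loop $x'$ in $O'$. Rescale $x'$ along the fibres by $t^l$, $l\in\mathbb Z$. The valuations of the loops $t^lx'$ run exactly once through the elements of $\mathfrak N'$ that restrict to $v(x)$ on $\mathfrak M$. Hence $\mathcal V'$ is the preimage of $\mathcal V$, and $\Pi_{X'}=\Pi_X$. Applying the same remark to $gx$, we get
$$F_\lambda(x,0)=\sqcup_{l\in\mathbb Z}F'_\lambda(t^lx',0),$$
with finitely many non-empty terms. Moreover $\det T_{O'}\cong\pi^*\det T_{G/H}$ equivariantly, and a $B$-eigensection of weight $\kappa_P$ is unique up to a scalar. So $w'=w\circ\pi$ and $\delta_{t^lx'}=\delta_x$. By additivity of the count of critical components,
\begin{align}\label{cover}
c_\lambda(\theta,0)=\sum_{\tilde\theta\in\mathfrak N',~\tilde\theta|_{\mathfrak M}=\theta}c'_\lambda(\tilde\theta,0).
\end{align}

The root $\sigma$ is not ambiguous for $X'$, and enlarging the lattice creates no new ambiguous root. After repeating the construction, we may assume that $X'$ has no ambiguous root. It still has the same $L$ and the same spherical roots as $X$, and \eqref{cover} still holds.

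\emph{Step-3: Comparison of dimensions.} By Step-1, the simple coroots of $\GN_{X'}$ are the elements of $\Pi_X$. The dimension of $V_\lambda^{\rm top}$ depends only on $\lambda$ and $L$. Write $\theta=\tilde\theta|_{\mathfrak M}$. From \eqref{branching} for $X$ and $X'$, together with \eqref{cover}, we get
\begin{align}\label{balance}
\sum_{\tilde\theta\in\mathcal V'\cap\mathfrak N_0'}c'_\lambda(\tilde\theta,0)\left(\dim E_\theta-\dim E'_{\tilde\theta}\right)=0.
\end{align}

By Theorem \ref{main-1}, the two Weyl groups act in the same way on $\mathbb Q\Pi_X$. So the positive coroots of the two groups span the same rays. Choose a vector $\gamma=\sum_\sigma a_\sigma(\gamma)\sigma$ on each of these rays. Weyl's dimension formula reads
$$\dim E_\theta=\prod_\gamma\left(1+\frac{|\la\gamma,\theta\ra|}{\sum_\sigma a_\sigma(\gamma)/m_\sigma}\right),\qquad
\dim E'_{\tilde\theta}=\prod_\gamma\left(1+\frac{|\la\gamma,\theta\ra|}{\sum_\sigma a_\sigma(\gamma)}\right).$$
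Hence every term in \eqref{balance} is non-negative.

Suppose that $m_\sigma>1$ for some $\sigma$. By Lemma \ref{directions}, we can choose $\lambda$ so that $V_\lambda^{\rm top}$ has an $\check A$-weight $\eta$ with $\la\sigma,\eta\ra\neq0$. The simple factor of $\GN_X$ containing the coroot $m_\sigma\sigma$ then acts non-trivially on some $E_\theta$ with $c_\lambda(\theta,0)>0$. The highest coroot $\gamma$ of this factor has $\la\gamma,\theta\ra\neq0$ and $a_\sigma(\gamma)>0$. So $\dim E_\theta>\dim E'_{\tilde\theta}$ for every $\tilde\theta$ over $\theta$. By \eqref{cover}, some term in \eqref{balance} is positive, a contradiction. Thus all $m_\sigma$ equal $1$.

The lattice $\mathfrak M+\mathbb Z\Pi_X$ has finite index in the cocharacter lattice $\mathfrak M_{\mathbb Q}\cap\mathfrak X(T)$ of $\check A$. The groups $G_X^\vee$ and $\GN_X$ have the same simple coroots and Weyl group. So this inclusion is induced by a central isogeny $G_X^\vee\to\GN_X$. By Step-1, its composition with $\GN_X\subset\check G$ is distinguished.
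\end{proof}

\subsection{Application to central fibres}
The correspondence of \cite{LL} between central fibres and faces of $\mathcal V$ now becomes the correspondence between standard Levi subgroups and faces of a Weyl chamber.

\begin{coro}
Up to conjugation by $\check T$, the following hold.
\begin{itemize}
\item[(1)] $\GN_X$ depends only on the open orbit $G/H$, and not on the affine embedding $X$ or the curve $C$.
\item[(2)] For $\theta\in\mathcal V\cap\mathfrak N$, the group $\GN_{X_\theta}$ of the central fibre of $\mathcal X_\theta$ is the standard Levi subgroup of $\GN_X$ with simple coroots $\Pi_X\cap\theta^\perp$.
\end{itemize}
\end{coro}

\begin{proof}
By Theorem \ref{main-2} and \cite{KS}, the $\check T$-conjugacy class of $\GN_X$ is determined by $\mathfrak M$ and $\Pi_X$. This gives (1). The variety $X_\theta$ has lattice $\mathfrak M$, and its tails are the tails of $X$ on which $\theta$ vanishes. So its spherical roots are $\Pi_X\cap\theta^\perp$, as in \cite[Section 4]{LL}. The Levi subgroup in (2) is thus the image of a distinguished morphism for $X_\theta$. Now apply Theorem \ref{main-2} to $X_\theta$.
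\end{proof}

\section{Appendix: A lemma on root systems}

\begin{lem}\label{root-lem}
Let $\sigma\in\Pi_X$ and $m\in\mathbb N_+$. Let $\beta$ be a root of $G$ such that
\begin{align}\label{root-cond}
\la\rho_L,\check\beta\ra=0\quad\text{and}\quad\la\chi,\check\beta\ra=\frac{2(\chi,\sigma)}{m(\sigma,\sigma)}~\text{for all}~\chi\in\mathfrak M_{\mathbb Q}.
\end{align}
Then either $m=1$ and $\beta$ is associated to $\sigma$, or $m=2$ and $\sigma$ is ambiguous.
\end{lem}

\begin{proof}
We first show that $\supp\,\beta\subset\supp\,\sigma$. Let $u$ be the product of the reflections in the roots associated to $\sigma$. It acts on $\mathfrak M_{\mathbb Q}$ as the orthogonal reflection in $\sigma$. This is clear if $\sigma$ is a root. Otherwise, (S1)--(S2) show that $\mathfrak M_{\mathbb Q}$ projects orthogonally onto $\mathbb Q\sigma$ in the span of $\supp\,\sigma$, and we have $u\sigma=-\sigma$. Hence \eqref{root-cond} gives
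$$\la\chi_0,\check\beta\ra+\la\chi_0,u^{-1}\check\beta\ra=\la\chi_0+u\chi_0,\check\beta\ra=0.$$
If $\beta$ were not supported in $\supp\,\sigma\cup\Pi_L$, then $\beta$ and $u^{-1}\beta$ would have the same sign and would not be roots of $L$. By \eqref{L-roots}, the two terms on the left would be non-zero and of the same sign. So $\beta$ is supported in $\supp\,\sigma\cup\Pi_L$. A root in $\Pi_L\setminus\supp\,\sigma$ is orthogonal to $\sigma$, hence to each root in $\supp\,\sigma$. Since $\supp\,\beta$ is connected and $\la\sigma,\check\beta\ra\neq0$, the claim follows.

The number $\la\sigma,\check\beta\ra=2/m$ is an integer, so there are two cases.

\emph{Case-1.} $m=1$. If $\sigma$ is a root, it has minimal length in its support, and $\la\sigma,\check\beta\ra=2$ forces $\beta=\sigma$. In type $A_1\times A_1$ we get $\beta=\alpha$ or $\alpha'$. In type $D_n$ we have $\check\beta=\varepsilon_1\pm\varepsilon_j$. By (S1), $\la\rho_L,\varepsilon_1\ra=0$ and $\la\rho_L,\varepsilon_j\ra=n-j$ for $j\geq2$. So $j=n$. In the last row, $\check\beta$ is $\varepsilon_i+\varepsilon_j$ or $2\varepsilon_i$, and $\rho_L$ restricts to $\varepsilon_1-\varepsilon_3$. So $\check\beta=\varepsilon_1+\varepsilon_3$ or $2\varepsilon_2$. In each case $\beta$ is associated to $\sigma$.

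\emph{Case-2.} $m=2$. In type $A_1$ and in the last three rows, $\sigma$ pairs evenly with every coroot of its support. So these do not occur, and $\sigma$ is a root. Put $\zeta=2\check\beta-\check\sigma\neq0$. Since $\sigma$ is orthogonal to $\rho_L$, \eqref{root-cond} gives
$$r(\zeta)=0\quad\text{and}\quad\la\rho_L,\zeta\ra=0.$$
By \eqref{L-roots}, $\zeta$ is not proportional to a coroot, because $\rho_L$ is non-zero on every coroot of $L$. We go through the remaining types.
\begin{itemize}
\item $G_2$: the line annihilated by $\sigma$ contains $\zeta$ and is spanned by a coroot. This is impossible.
\item $B_n$: here $\check\beta=\varepsilon_1\pm\varepsilon_j$, and $\zeta=\pm2\varepsilon_j$ is a coroot. This is impossible.
\item $C_n$: either $\zeta=\pm(\varepsilon_1-\varepsilon_2)$ is a coroot, or $\zeta=\pm(\varepsilon_1-\varepsilon_2)\pm2\varepsilon_j$ with $j\geq3$. By (S1), $\la\rho_L,\varepsilon_1-\varepsilon_2\ra\in\{0,1\}$ and $\la\rho_L,2\varepsilon_j\ra\geq2$. Both alternatives are impossible.
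\item $F_4$: here $\check\beta$ is $\varepsilon_1\pm\varepsilon_j$ or $\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3\pm\varepsilon_4$. By (S1), $\rho_L$ restricts to $\frac12(5\varepsilon_2+3\varepsilon_3+\varepsilon_4)$. So $\la\rho_L,\check\beta\ra\notin\mathbb Z$, contrary to \eqref{root-cond}.
\item $A_n$: here $\zeta=\pm(\varepsilon_1-2\varepsilon_j+\varepsilon_{n+1})$ with $2\leq j\leq n$. By (S1), $r(\zeta)=\pm(r(\check\alpha_1)-r(\check\alpha_n))$.
\end{itemize}
Only the last type can occur, and then $\sigma$ is ambiguous.
\end{proof}

\end{document}
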